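\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Sharp double exponential bounds]{Sharp double exponential bounds for critically bounded solutions of the energy supercritical nonlinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how large a solution of the energy supercritical nonlinear heat equation can be after unit time if its critical Lebesgue norm stays below $A$. We prove the upper bound $\exp\exp(A^C)$ for every supercritical exponent; the previous bound had four exponentials. We also prove the lower bound $\exp\exp(A^c)$ for a range of exponents in every dimension $n\ge4$. In this range the number of exponentials is thus exactly two, and the loss caused by Carleman inequalities cannot be avoided by any method.

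The upper bound combines approximate self-similarity with a unique continuation argument that passes between concentration points in logarithmically many steps. The lower bound comes from a new family of nonradial backward self-similar solutions with polynomially large cores and exponentially small tails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns real-valued solutions of
\begin{equation}\label{eq:main}
u_t=\Delta u+|u|^{p-1}u,\qquad x\in\R^n,\quad n\ge3,\quad p>p_S:=\frac{n+2}{n-2}.
\end{equation}
Put $\beta:=1/(p-1)$ and $q_c:=n(p-1)/2$. The rescaling $u_\lambda(x,t):=\lambda^{2\beta}u(\lambda x,\lambda^2t)$ preserves both the equation and the $L^{q_c}(\R^n)$-norm.

Giga and Kohn \cite{GK87} asked whether Lebesgue norms diverge at a finite blow-up time $T$, and how fast. Divergence of the critical norm was proved by Mizoguchi and Souplet \cite{MS19} for type I blow-up, and by Miura and Takahashi \cite{MT1,MT2} for every blow-up with $p>p_S$. The quantitative form of this problem is to estimate
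\[
\cF(A):=\sup\Big\{\|u(\cdot,0)\|_{L^\infty(\R^n)};\ \sup_{-1<t\le0}\|u(\cdot,t)\|_{L^{q_c}(\R^n)}\le A\Big\},
\]
where $u$ ranges over the bounded solutions of \eqref{eq:main} in $\R^n\times(-1,0]$. Barker, Miura and Takahashi \cite{BMT} proved
\[
\cF(A)\le\exp\exp\exp\exp(A^C).
\]
They followed the scheme of Tao \cite{Ta21}, who obtained three exponentials for the three-dimensional Navier--Stokes equations, and of Palasek \cite{Pa22}, who obtained four in higher dimensions. In the other direction, solutions for which $\int|u|^{q_c}dx$ grows like $\log(1/(T-t))$, such as those in \cite{MuS21}, give only $\cF(A)\ge\exp(cA^{q_c})$. One might suspect that every further exponential is an artifact of the method.

\begin{question}\label{q1}
How many exponentials does $\cF$ really contain?
\end{question}

A parallel question arises for blow-up solutions with
\begin{equation}\label{eq:LorT}
\sup_{0<t<T}\|u(\cdot,t)\|_{L^{q_c,\infty}(\R^n)}\le M.
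\end{equation}
For these, \cite[Theorem 2]{BMT} bounds $\int|u|^{q_c}dx$ from below by $\log(t/(T-t))$ times the coefficient $\exp(-\exp\exp(M^C))$.

\begin{question}\label{q2}
Can this coefficient be chosen independently of $M$? If not, how small must it be?
\end{question}

\subsection{Statement of results}
Our upper bounds hold for all $p>p_S$. The matching examples are constructed when
\begin{equation}\label{eq:range}
n=4,\ \ p_S<p<5,\qquad\text{or}\qquad n\ge5,\ \ p_S<p<3,\ \ p\ne7/3.
\end{equation}
This includes $p=2$ in every dimension in which it is supercritical. In the statements below, the positive constants $c$, $C$ and the meaning of `large' depend only on $n$ and $p$.

The first theorem answers Question \ref{q1} in the range \eqref{eq:range}.

\begin{theorem}\label{thm:F}
Let $n\ge3$, $p>p_S$, and let $A$ be large.
\begin{enumerate}[(i)]
\item We have $\cF(A)\le\exp\exp(A^C)$.
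\item If \eqref{eq:range} holds, then $\cF(A)\ge\exp\exp(A^c)$.
\end{enumerate}
\end{theorem}

The second does the same for Question \ref{q2}.

\begin{theorem}\label{thm:log}
Let $n\ge3$, $p>p_S$, and let $M$ be large.
\begin{enumerate}[(i)]
\item Every solution with initial data in $L^{q_c}(\R^n)$ which blows up at $T<\infty$ and satisfies \eqref{eq:LorT} obeys
\[
\liminf_{t\to T}\frac{1}{\log(1/(T-t))}\int_{\R^n}|u(x,t)|^{q_c}dx\ge e^{-M^C}.
\]
\item If \eqref{eq:range} holds, there is such a solution, with continuous compactly supported initial data, for which
\[
\limsup_{t\to T}\frac{1}{\log(1/(T-t))}\int_{\R^n}|u(x,t)|^{q_c}dx\le e^{-M^c}.
\]
\end{enumerate}
\end{theorem}

Theorem \ref{thm:F} (i) also removes two logarithms from the rate in \cite[Theorem 1]{BMT}.

\begin{corollary}\label{cor:rate}
Let $n\ge3$ and $p>p_S$. If a solution with initial data in $L^{q_c}(\R^n)$ blows up at $T<\infty$, then for all $t$ close to $T$,
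\[
\sup_{0<t'\le t}\|u(\cdot,t')\|_{L^{q_c}(\R^n)}\ge\Big(\log\log\frac1{T-t}\Big)^c.
\]
\end{corollary}

The examples come from backward self-similar solutions $(T-t)^{-\beta}W(x/\sqrt{T-t})$. Their profiles solve
\begin{equation}\label{eq:profile}
\cL W+|W|^{p-1}W=0\quad\text{in }\R^n,\qquad \cL:=\Delta-\frac y2\cdot\nabla-\beta.
\end{equation}

\begin{theorem}\label{thm:profile}
Assume \eqref{eq:range}. For every large even integer $K$ there is a sign-changing nonradial solution $W\in C^2(\R^n)$ of \eqref{eq:profile} with
\[
\beta^\beta\le\|W\|_{L^\infty(\R^n)}\le K^C,\qquad |W(y)|\le e^{-cK}|y|^{-2\beta}\quad\text{for }|y|^2\ge2n.
\]
\end{theorem}

The upper bounds follow from a local estimate.

\begin{proposition}[main quantitative estimate]\label{pro:main}
Let $n\ge3$, $p>p_S$, and let $u$ be a bounded solution of \eqref{eq:main} in $\R^n\times(-1,0]$ with
\begin{equation}\label{eq:Lor}
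\sup_{-1<t<0}\|u(\cdot,t)\|_{L^{q_c,\infty}(\R^n)}\le M
\end{equation}
for some large $M$. Then for every $x_0\in\R^n$,
\[
|u(x_0,0)|\le\exp\Big(e^{M^C}\Big(1+\int_{B(x_0,1)}|u(x,0)|^{q_c}dx\Big)\Big).
\]
\end{proposition}

\subsection{Comparison with previous literature}
As in \cite{Ta21,BP21,BMT}, we show that a large value of $u$ forces some critical mass at the final time on many scales, and then we sum over the scales. The summation costs one exponential and the Carleman inequalities cost another. The two further exponentials in \cite{BMT} come from a pigeonhole search for an annulus of regularity and from iterated unique continuation along a thin region. We avoid both.

The Giga--Kohn monotonicity formula makes $u$ self-similar up to an error $e^{-M^C}$ on all but exponentially many scales. We can afford to discard the exceptional ones. On the other scales, self-similarity gives an annulus of regularity at polynomial distance. This quantifies an idea of Miura and Takahashi \cite{MT2}. The gain from such an annulus was exploited by Barker \cite{Ba25} for Navier--Stokes flows with approximately axisymmetric data. See also \cite{OP23} for a double exponential bound for axisymmetric flows.

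Inside the annulus there may be $M^C$ concentration points, near which the coefficients are uncontrolled. A halving argument finds a cluster of these points which can be encircled after only $O(\log M)$ applications of a three-ball inequality. Since $p>p_S$, the Pohozaev identity prevents the solution from being very small on the encircling sphere. We then pass to the final time by a quantitative version of the half-space backward uniqueness theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. Our weight is a bounded relative of the one in \cite[Proposition 4.2]{Ta21}. From \cite{BMT} we use only the two facts in Lemma \ref{lem:known}.

We know of no earlier lower bound beyond a single exponential in a problem of this type. Radial solutions of \eqref{eq:profile} have long been studied; see \cite{QS} and \cite{CRS}. To our knowledge, the profiles in Theorem \ref{thm:profile} are the first nonradial ones that decay at infinity. By \cite{MS19}, a nonzero bounded profile cannot lie in $L^{q_c}$. Ours miss this space only by an exponentially small tail. They oscillate with frequency $K$ in a thin neighborhood of a compact manifold, and the oscillation makes them decay rapidly away from it. Blow-up along collapsing tubes also occurs in \cite{dPMWZ}, but there it is of type II.

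The construction borrows three ideas from elliptic theory. These are the use of symmetry to gain compactness and force sign changes \cite{Di86,BW93}, the truncation of del Pino and Felmer \cite{dPF96}, and the alternation of a gradient flow with a translation flow due to Byeon and Tanaka \cite{BT13}. No uniqueness or nondegeneracy of a limit problem is needed. Theorem \ref{thm:log} (ii) uses stability of finite codimension, as does \cite{CRS} for radial profiles.

\subsection{Final remarks}
The restriction \eqref{eq:range} comes from the compact embedding in Section \ref{sec:profile}. We do not prove a double exponential lower bound outside this range, in particular for $n=3$. We do not match the exponents $c$ and $C$. Our examples vary with $A$, so we do not claim that Corollary \ref{cor:rate} is optimal for an individual solution.

\subsection{Organization of the paper}
Section \ref{sec:eps} describes a solution on an almost self-similar scale. Section \ref{sec:Carl} contains the Carleman inequalities. Proposition \ref{pro:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:profile} in Section \ref{sec:profile}. The remaining results are deduced in Section \ref{sec:proof}.

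\subsection{Notation}
We write $B(x,r)$ for the open ball, $B(r):=B(0,r)$ and $\rho(y):=e^{-|y|^2/4}$. The constants $c,C>0$ depend only on $n$ and $p$ and may change between occurrences. We set
\[
m:=\frac{2(p+1)}{p-1}=2+4\beta.
\]
Then $p>p_S$ is equivalent to $m<n$, and $(p+1)/q_c=m/n$.

\subsection{Notions of solutions}
All solutions are classical, that is, of class $C^{2,1}$. The solution with initial data in $L^{q_c}$ is the unique maximal one in $C([0,T);L^{q_c})\cap L^\infty_{\rm loc}((0,T);L^\infty)$. If $T<\infty$, then by \cite[Proposition 23.1]{QS},
\begin{equation}\label{eq:ODE}
\|u(\cdot,t)\|_{L^\infty}\ge\beta^\beta(T-t)^{-\beta}.
\end{equation}

\section{Estimates via $\eps$-regularity}\label{sec:eps}

Let $u$ be as in Proposition \ref{pro:main}. Fix $0<\lambda\le1/16$, and set
\[
w(y,s):=e^{-\beta s}u_\lambda(e^{-s/2}y,-e^{-s}),\qquad s\ge-1.
\]
Then
\begin{equation}\label{eq:w}
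w_s=\cL w+|w|^{p-1}w,\qquad\|w(\cdot,s)\|_{L^{q_c,\infty}}\le M.
\end{equation}
The Giga--Kohn energy is
\[
E(s):=\int_{\R^n}\Big(\frac12|\nabla w|^2+\frac\beta2w^2-\frac{|w|^{p+1}}{p+1}\Big)\rho\,dy.
\]

\begin{lemma}\label{lem:known}
Let $\eps:=M^{-4(p+1)^2}$.
\begin{enumerate}[(i)]
\item For $s\ge-1$ we have $0\le E(s)\le CM^{2p}$ and $E'(s)=-\int w_s^2\rho\,dy$.
\item Let $x_0\in\R^n$, $-1\le t_0\le0$ and $0<r\le1$. If
\[
\int_{t_0-r^2}^{t_0-r^2/2}\int_{B(x_0,Mr)}|u_\lambda|^{p+1}dxdt\le\eps r^{n+2-m},
\]
then $|u_\lambda(x_0,t_0)|\le r^{-2\beta}$ and $|\nabla u_\lambda(x_0,t_0)|\le r^{-2\beta-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), see \cite{GK87} and \cite[Lemmas 8 and 9]{BMT}. Part (ii) is \cite[Proposition 7]{BMT}, with $\delta=\lambda r$ and $A=M$ in the notation used there.
\end{proof}

Since $2<p+1<q_c$, a function $f$ with $\|f\|_{L^{q_c,\infty}}\le CM$ satisfies
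\begin{equation}\label{eq:interp}
\int_G|f|^{p+1}\le CM^{p+1}|G|^{1-m/n},\qquad\|f\|_{L^{p+1}(G)}\le CM\|f\|_{L^2(G)}^{\vartheta}
\end{equation}
for every measurable set $G$, where $\vartheta=\vartheta(n,p)\in(0,1)$. Together with Lemma \ref{lem:known} (i), this gives
\begin{equation}\label{eq:H1}
\int_{\R^n}(|\nabla w|^2+w^2)\rho\,dy\le CM^{2p}\qquad\text{for }s\ge-1.
\end{equation}

Let $R:=M^{C_*}$, where $C_*=C_*(n,p)$ is large and is chosen last. Until the end of the proof of Proposition \ref{pro:onescale}, no constant $C$ depends on $C_*$. We call the scale $\lambda$ \emph{quiet} if
\begin{equation}\label{eq:quiet}
\int_{-1}^2\int_{\R^n}w_s^2\rho\,dyds\le e^{-R^2}.
\end{equation}
On $B(R)$ we have $\rho\ge e^{-R^2/4}$. Hence \eqref{eq:quiet} and \eqref{eq:interp} imply
\begin{equation}\label{eq:close}
\|w(\cdot,s)-w(\cdot,s')\|_{L^{p+1}(B(R))}\le e^{-R}\qquad\text{for }s,s'\in[-1,2].
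\end{equation}

\begin{lemma}[Annulus of regularity]\label{lem:annulus}
There is $R_0=M^C\ge2M$ such that, if $\lambda$ is quiet, then $|u_\lambda|\le1$ and $|\nabla u_\lambda|\le1$ on $\{R_0\le|x|\le R/4\}\times[-1,0]$.
\end{lemma}

\begin{proof}
Let $M\le|x_0|\le R/4$. By a change of variables and \eqref{eq:close},
\[
\int_{-2}^{-1/2}\int_{B(x_0,M)}|u_\lambda|^{p+1}dxdt\le C\int_{-1}^1\int_{B(e^{s/2}x_0,2M)}|w(y,0)|^{p+1}dyds+Ce^{-R}.
\]
A given $y$ lies in the moving ball only for $s$ in a set of measure at most $CM/|x_0|$. The union of the moving balls has measure at most $CM^{n-1}|x_0|$. By \eqref{eq:interp}, the right-hand side is at most $CM^{n+p+1}|x_0|^{-m/n}+Ce^{-R}$. This is less than $\eps$ when $|x_0|\ge M^C$. Now apply Lemma \ref{lem:known} (ii) with $r=1$.
\end{proof}

\begin{lemma}[Concentration points]\label{lem:points}
There is $J=M^C$ with the following property. Let $\lambda$ be quiet, $s\in[\log2,\log4]$ and $R^{-1}\le\ell\le R_0^{-1}$. Then there is a set $Y\subset B(e^{s/2}R_0)$ with at most $J$ elements such that
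\begin{align}
&|w(y,s)|\le\ell^{-2\beta}&&\text{if }|y|\le100R_0\text{ and }\dist(y,Y)\ge6M\ell,\label{eq:away}\\
&\|w(\cdot,s)\|_{L^2(B(a,3M\ell))}\ge(\ell/M)^C&&\text{for every }a\in Y.\label{eq:near}
\end{align}
If moreover $|u_\lambda(0,0)|>1$, then
\begin{equation}\label{eq:origin}
\|w(\cdot,s)\|_{L^2(B(2M))}\ge M^{-C}.
\end{equation}
\end{lemma}

It is important that $J$ does not depend on $\ell$.

\begin{proof}
Let $S:=\{|y|\le100R_0;\ |w(y,s)|>\ell^{-2\beta}\}$. By Lemma \ref{lem:annulus}, $S\subset B(e^{s/2}R_0)\subset B(2R_0)$. For $a\in S$, the conclusion of Lemma \ref{lem:known} (ii) with $r=\ell$ fails at $(e^{-s/2}a,-e^{-s})$. Hence there is $s'\in[s-4\ell^2,s]$ with
\[
\int_{B(e^{(s'-s)/2}a,\,2M\ell)}|w(y,s')|^{p+1}dy\ge c\eps\ell^{n-m}.
\]
The center of this ball is within $2\ell^2|a|\le4\ell$ of $a$. By \eqref{eq:close} and $\ell\ge R^{-1}$,
\begin{equation}\label{eq:mass}
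\int_{B(a,3M\ell)}|w(y,s)|^{p+1}dy\ge c\eps\ell^{n-m}.
\end{equation}
Let $Y$ be a maximal subset of $S$ whose points are at mutual distance at least $6M\ell$. Then \eqref{eq:away} holds, and \eqref{eq:near} follows from \eqref{eq:mass} and \eqref{eq:interp}. Summing \eqref{eq:mass} over $Y$ and using \eqref{eq:interp} again, we get
\[
c\eps\ell^{n-m}\,\#Y\le CM^{p+1}\big((M\ell)^n\,\#Y\big)^{1-m/n}.
\]
The powers of $\ell$ cancel, so $\#Y\le M^C$. Finally, \eqref{eq:origin} follows in the same way from Lemma \ref{lem:known} (ii) at $(0,0)$ with $r=1$.
\end{proof}

\section{Carleman inequalities}\label{sec:Carl}

In this section the constants depend only on $n$.

\begin{lemma}[Three balls]\label{lem:three}
Let $\Lambda\ge1$, and let $v\in C^2(\overline{B(4)})$ satisfy $|\Delta v|\le\Lambda(|v|+|\nabla v|)+|f|$. Then for $\tau\ge C\Lambda^2$,
\[
\|v\|_{H^1(B(2))}\le e^{2\tau}\big(\|v\|_{H^1(B(1))}+\|f\|_{L^2(B(4))}\big)+e^{-c\tau}\|v\|_{H^1(B(4))}.
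\]
\end{lemma}

\begin{proof}
Let $\varphi(x):=e^{-\kappa|x|^2}$ with $\kappa=\kappa(n)$ large. H\"ormander's Carleman estimate (see \cite[Section 3]{LL12}) gives
\[
\tau\int e^{2\tau\varphi}(z^2+|\nabla z|^2)\le C\int e^{2\tau\varphi}|\Delta z|^2
\]
for $\tau\ge C$ and $z\in C_c^2(\{1/2<|x|<4\})$. Take $z=\chi v$, where the cut-off $\chi$ equals $1$ for $1\le|x|\le3$. For $\tau\ge C\Lambda^2$, the terms involving $v$ and $\nabla v$ on $\{1\le|x|\le3\}$ are absorbed. Hence
\[
\|v\|_{H^1(B(2)\setminus B(1))}\le C\Lambda e^{\tau}\big(\|v\|_{H^1(B(1))}+\|f\|_{L^2(B(4))}\big)+C\Lambda e^{-c_1\tau}\|v\|_{H^1(B(4))}
\]
with $c_1=e^{-4\kappa}-e^{-9\kappa}$. The lemma follows.
\end{proof}

\begin{lemma}[Backward uniqueness]\label{lem:BU}
There are $d_0\ge5$ and $C_0$ with the following property. Let $a\ge C_0$ and $D:=\{x_1>0,\ |x|<C_0a^2\}$. If $v\in C^{2,1}(D\times[-1,0])$ satisfies $|v|\le1$, $|\nabla v|\le1$ and $|v_t-\Delta v|\le|v|$, then
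\[
\int_{-1/2}^0\|v(\cdot,t)\|_{H^1(B(d_0e_1,1))}^2dt\le e^{-a}+e^{C_0a^2}\int_Dv(x,0)^2dx.
\]
\end{lemma}

\begin{proof}
Let $\kappa\ge2$ be fixed below, and put $L:=ae^\kappa$. Take a cut-off $\chi$ with uniformly bounded derivatives which is supported in $\{x_1\ge1,\ |x|\le2L^2+1\}$ and equals $1$ on $\{x_1\ge2,\ |x|\le2L^2\}$. For $0\le t\le1$ set
\[
z(x,t):=\chi(x)e^{-\sqrt{1+|x|^2}}\,v(x,-t).
\]
With $G:=\{x_1>0\}\cap(\{x_1<2\}\cup\{|x|>2L^2\})$, we have
\begin{equation}\label{eq:zineq}
|z_t+\Delta z|\le C(|z|+|\nabla z|)+Ce^{-|x|}\mathbf 1_G.
\end{equation}
Define
\[
\varphi(x,t):=a\big(e^{\kappa(1-t)}-1\big)L\big(1-e^{-x_1/L}\big),\qquad V:=\varphi_1^2-\varphi_t,
\]
where the subscript $1$ denotes $\partial_{x_1}$. For $x_1\ge0$,
\[
0\le\varphi\le\min(Lx_1,L^2),\quad|\varphi_{11}|,|\varphi_{1111}|\le1,\quad\varphi_{tt}=-\kappa\varphi_t\ge0,\quad-\varphi_{1t}\ge\kappa\varphi_1\ge0.
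\]
For $x_1\ge1$ we also have $1\le V\le(1+\kappa)L^2$.

Let $Z:=e^\varphi z$. Then $e^\varphi(z_t+\Delta z)=PZ+QZ$, where $P:=\Delta+V$ and $Q:=\partial_t-2\varphi_1\partial_1-\varphi_{11}$. Integration by parts gives
\begin{align*}
2\iint PZ\,QZ&=\Big[\int(VZ^2-|\nabla Z|^2)dx\Big]_{t=0}^{t=1}+4\iint\varphi_{11}Z_1^2\\
&\quad+\iint\big(\varphi_{tt}-4\varphi_1\varphi_{1t}+4\varphi_1^2\varphi_{11}-\varphi_{1111}\big)Z^2,
\end{align*}
first for smooth $Z$ and then by approximation. The last coefficient is at least $(\kappa-1)V$ on the support of $Z$. At $t=1$ we have $\varphi=0$, so $\int|\nabla Z|^2dx\le C$. Also $\int_Ge^{2\varphi-2|x|}dx\le Ce^{4L}$. Writing $\|\cdot\|$ for the space-time $L^2$-norm, we deduce from \eqref{eq:zineq} that
\[
\|PZ\|^2+(\kappa-1)\|V^{1/2}Z\|^2\le C\big(\|V^{1/2}Z\|^2+\|\nabla Z\|^2\big)+Ce^{4L}+\int VZ^2\big|_{t=0}dx,
\]
with $C$ independent of $\kappa$. Moreover,
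\[
\|\nabla Z\|^2=\|V^{1/2}Z\|^2-\iint Z\,PZ\le\|V^{1/2}Z\|^2+\|PZ\|\,\|V^{1/2}Z\|.
\]
We fix $\kappa=\kappa(n)$ so large that the first term on the right-hand side of the previous inequality is absorbed. Then
\[
\iint e^{2\varphi}(z^2+|\nabla z|^2)\le Ce^{4L}+CL^2e^{2L^2}\int_Dv(x,0)^2dx.
\]
Let $d_0:=4e^\kappa+3$. On $B(d_0e_1,1)\times[0,1/2]$ we have $\chi=1$ and $2\varphi\ge a(d_0-1)=4L+2a$. The lemma follows once $C_0$ is large.
\end{proof}

\section{Proof of main quantitative estimate}\label{sec:main}

We return to the setting of Section \ref{sec:eps} and put $x_*:=(R_0+d_0)e_1$. The next proposition carries a lower bound into the annulus of regularity at the cost of a single exponential.

\begin{proposition}[Unique continuation between concentration points]\label{pro:UC}
There is $N=M^C$ with the following property. Suppose that $\lambda$ is quiet and $|u_\lambda(0,0)|>1$. If $s\in[\log2,\log4]$ and $\|w_s(\cdot,s)\|_{L^2(B(R))}\le e^{-R}$, then
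\[
\|w(\cdot,s)\|_{H^1(B(e^{s/2}x_*,1))}\ge e^{-N}.
\]
\end{proposition}

\begin{proof}
We suppress the fixed time $s$ and write $y_*:=e^{s/2}x_*$. Let $Y$ be given by Lemma \ref{lem:points} with
\[
\ell:=R_0^{-2}J^{-7}M^{-2}.
\]
Then $|y_*|\le3R_0$, $Y\subset B(2R_0)$ and $\dist(y_*,Y)\ge5$.

\smallskip
\noindent\textbf{Step 1: moves}

Call a ball $B(y,r)$ \emph{admissible} if $r\ge6M\ell$, $\dist(y,Y)\ge5r$ and $B(y,4r)\subset B(100R_0)$. A \emph{move} replaces an admissible ball $B(y,r)$ by any ball contained in $B(y,2r)$.

If $B(y,r)$ is admissible, then \eqref{eq:w} and \eqref{eq:away} give $|\Delta w|\le M^C(|w|+|\nabla w|)+|w_s|$ in $B(y,4r)$. By \eqref{eq:H1}, $\|w\|_{H^1(B(100R_0))}\le e^{M^C}$. We rescale and apply Lemma \ref{lem:three} with $\tau=N'/4$. This yields $\theta=\theta(n)\in(0,1)$ and $N_0=M^C$ such that
\begin{equation}\label{eq:move}
\|w\|_{H^1(B(y,r))}\le e^{-N'}\ \Longrightarrow\ \|w\|_{H^1(B(y,2r))}\le e^{-\theta N'}\qquad\text{if }N_0\le N'\le R.
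\end{equation}
Since $\theta^{C\log M}$ is a fixed negative power of $M$, iterating \eqref{eq:move} reduces the proposition to the following claim.

\emph{Starting from $B(y_*,1)$, one can reach in at most $C\log M$ moves a ball on which the $H^1$-norm of $w$ is at least $M^{-C}$.}

If $Y=\emptyset$, we double the radius until the ball contains $B(2M)$, and we use \eqref{eq:origin}. Assume from now on that $Y\ne\emptyset$. Call $B(y,r)$ \emph{tight} if $\dist(y,Y)=5r$. By doubling, we reach in $C\log M$ moves a tight ball centered at $y_*$, with radius between $1$ and $R_0$.

\smallskip
\noindent\textbf{Step 2: an alternative}

Let $B(y,r)$ be tight with $r\le R_0$ and $r':=r/100\ge6M\ell$. We can shrink it to $B(y,r')$ and slide this ball along any curve of length at most $9r$ which stays at distance at least $5r'$ from $Y$. This takes at most $901$ moves.

Choose $a\in Y$ with $|y-a|=5r$, and let $\Sigma:=\partial B(a,r)$. Every point $x$ of the segment $[y,a]$ satisfies $\dist(x,Y)=|x-a|$. Sliding along this segment, we reach a tight ball $B(y',r')$ with $|y'-a|=5r'$. We may also stop where the segment crosses $\Sigma$ and continue along an arc of a great circle. Therefore one of the following holds.
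\begin{enumerate}[(a)]
\item We have $\dist(\Sigma,Y)\ge5r'$, and every $B(x,r')$ with $x\in\Sigma$ can be reached in $901$ moves.
\item A second tight ball $B(y'',r')$, with $y''\in\Sigma$, can be reached in $901$ moves.
\end{enumerate}
In case (b), $y''$ is the first point at distance $5r'$ from $Y$ on an arc leading to a point at smaller distance. We have $|y'-y''|\ge95r'$. Thus $B(y',10r')$ and $B(y'',10r')$ are disjoint subsets of $B(y,10r)$, and each contains a point of $Y$. One of them contains at most half of the points of $Y\cap B(y,10r)$.

\smallskip
\noindent\textbf{Step 3: halving}

We first pass repeatedly from $B(y,r)$ to $B(y',r')$, until $r\le R_0^{-2}$ for the first time. This takes $C\log M$ moves. After that, whenever (a) fails, we pass to whichever of the two balls in (b) has the smaller count. The number $\#(Y\cap B(y,10r))$ lies between $1$ and $J$, so this can happen at most $\log_2J$ times. All the radii $r'$ that occur satisfy
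\[
r'\ge100^{-2-\log_2J}R_0^{-2}\ge10^{-4}J^{-7}R_0^{-2}\ge6M\ell,
\]
as Step 2 requires. Hence after $C\log M$ moves we arrive at a tight ball with $r\le R_0^{-2}$ for which (a) holds.

\smallskip
\noindent\textbf{Step 4: the Pohozaev identity}

For this ball, take a cut-off $\chi\in C_c^\infty(B(a,r))$ equal to $1$ on $B(a,r-r'/2)$, and put $v:=\chi w$. Let $G:=B(a,r)\setminus B(a,r-r'/2)$. The bound \eqref{eq:away} holds on $G$. By \eqref{eq:w},
\[
\Delta v+|v|^{p-1}v=\frac y2\cdot\nabla v+\beta v+h,\qquad\|h\|_{L^2}\le e^{-R}+M^C\|w\|_{H^1(G)}.
\]
Since $v$ has compact support,
\[
\Big(\frac{n-2}2-\frac n{p+1}\Big)\int|\nabla v|^2=\int(\Delta v+|v|^{p-1}v)\Big((y-a)\cdot\nabla v+\frac n{p+1}v\Big)dy.
\]
The constant on the left is positive because $p>p_S$. With the Poincar\'e inequality, we obtain
\[
\|\nabla v\|_{L^2}\le Cr\big(R_0\|\nabla v\|_{L^2}+\|h\|_{L^2}\big).
\]
As $rR_0\le R_0^{-1}$, it follows that $\|v\|_{L^2}\le\|h\|_{L^2}$. On the other hand, $\|v\|_{L^2}\ge M^{-C}$ by \eqref{eq:near}. Thus $\|w\|_{H^1(G)}\ge M^{-C}$. The set $G$ is covered by $C$ balls $B(x,r')$ with $x\in\Sigma$, so one of these balls proves the claim.
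\end{proof}

\begin{proposition}[One scale]\label{pro:onescale}
If $C_*$ is large, $\lambda$ is quiet and $|u_\lambda(0,0)|>1$, then
\[
\int_{\lambda\le|x|\le R\lambda}|u(x,0)|^{q_c}dx\ge e^{-R}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:quiet} and Chebyshev's inequality, Proposition \ref{pro:UC} applies for all $s$ in a subset of $[\log2,\log4]$ of measure at least $1/2$. Hence
\[
\int_{-1/2}^{-1/4}\|u_\lambda(\cdot,t)\|_{H^1(B(x_*,1))}^2dt\ge ce^{-2N}.
\]
Take $a:=3N$, and let $C_*$ be so large that $R_0+C_0a^2\le R/4$. By Lemma \ref{lem:annulus}, we may apply Lemma \ref{lem:BU} to $u_\lambda(x+R_0e_1,t)$. We obtain
\[
\int_{D+R_0e_1}u_\lambda(x,0)^2dx\ge e^{-M^C}.
\]
Since $|D|\le M^C$, H\"older's inequality gives a lower bound of the same form for the integral of $|u_\lambda(\cdot,0)|^{q_c}$. This exceeds $e^{-R}$ for large $C_*$. It remains to undo the scaling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:main}]
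We may assume that $x_0=0$ and $|u(0,0)|>1$. Consider the scales $\lambda=e^{-j}$ with integers $j\ge3$. Replacing $j$ by $j+1$ shifts $w$ by $2$ in the variable $s$. By Lemma \ref{lem:known} (i), at most $CM^{2p}e^{R^2}$ of these scales fail to be quiet. Proposition \ref{pro:onescale} applies to every other $j$ with
\[
\log R\le j<\frac1{2\beta}\log|u(0,0)|.
\]
The corresponding annuli lie in $\overline{B(1)}$, and each point belongs to at most $1+\log R$ of them. Therefore
\[
\frac{\log|u(0,0)|}{2\beta}\le1+\log R+CM^{2p}e^{R^2}+(1+\log R)e^R\int_{B(1)}|u(x,0)|^{q_c}dx.
\]
Since $R=M^{C_*}$, this is the required estimate.
\end{proof}

\section{Self-similar solutions with small tails}\label{sec:profile}

In this section we prove Theorem \ref{thm:profile}.

\subsection{The symmetry class}
Let $k$ be the integer with $2k-1\le m<2k+1$, and let $l:=n-2k\ge0$. Put $j:=1$ if $l=0$ and $j:=2$ otherwise. Set
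\[
d:=k+j,\qquad\bar n:=2k+j-1.
\]
Condition \eqref{eq:range} says that either $3<m<4=n$, or $4<m<n$ and $m\ne5$. In both cases,
\begin{equation}\label{eq:dims}
k\ge2,\qquad3\le d<m<\bar n.
\end{equation}
Let $q:=(p+1)/2$, so that $(q-1)m=2q$, and let $r_0:=\sqrt{2(\bar n-m)}$.

Write $y=(z,\zeta)\in\C^k\times\R^l$. Put $\xi:=\zeta$ if $l=1$, and $\xi:=|\zeta|-\sqrt{2(l-1)}$ if $l\ge2$. Define
\[
\Pi(y):=(|z|-r_0,\xi)\in\R^j.
\]
If $l=0$, the variable $\xi$ and all second components are omitted, here and below. The compact set $\Pi^{-1}(0)$ lies on the sphere $|y|^2=2(n-m)$.

The real orthogonal group $O(k)$ acts on $z$, and $SO(l)$ acts on $\zeta$. We call a function \emph{invariant} if it is invariant under both. Near $\Pi^{-1}(0)$, invariant functions depend only on $(z,\xi)\in\R^{\bar n}$, and the length of their gradient is the Euclidean one in these variables. The measure $\rho\,dy$ becomes
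\begin{equation}\label{eq:measure}
e^{-|z|^2/4}h(\xi)\,dzd\xi,\qquad(\log h)'(\xi)=-\gamma\xi+O(\xi^2),
\end{equation}
where $\gamma=1/2$ if $l=1$ and $\gamma=1$ if $l\ge2$.

Invariant functions supported in a small fixed neighborhood of $\Pi^{-1}(0)$ satisfy
\begin{equation}\label{eq:Sob}
\|v\|_{L^{2d/(d-2)}}\le C\|v\|_{H^1}.
\end{equation}
Indeed, write $z=z'+iz''$. By an invariant partition of unity and symmetry, we may assume that $|z'|\ge r_0/4$ on the support. Rotating $z'$ to $|z'|e_1$ turns both integrals into integrals over the $d$ variables $(|z'|,z'',\xi)$, with a density bounded above and below. So \eqref{eq:Sob} follows from the Sobolev inequality in $\R^d$. Note that $p+1<2d/(d-2)$, because $d<m$.

For an even integer $K$, let $H$ be the Hilbert space of invariant functions with
\[
w(e^{i\pi/K}z,\zeta)=-w(z,\zeta),\qquad\|w\|^2:=\int(|\nabla w|^2+\beta w^2)\rho\,dy<\infty.
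\]
Let $\cS$ be its unit sphere, and let $e_w$ be the measure $(|\nabla w|^2+\beta w^2)\rho\,dy$. The function $\theta\mapsto w(e^{i\theta}z,\zeta)$ has only Fourier modes of order at least $K$. Consequently,
\begin{equation}\label{eq:Hardy}
K^2\int_Gw^2\rho\le Ce_w(G)\qquad\text{if }w\in H,\ G=\Pi^{-1}(G'),\ G'\subset B(1).
\end{equation}

\subsection{The truncated functional}
We choose $\delta=\delta(n,p)$ small, and then $K$ large. Until $\delta$ is fixed in Subsection \ref{sub:decay}, all constants, including those in $O(\cdot)$, are independent of $\delta$ and $K$.

Let $\Omega:=\{|\Pi|<9\delta\}$. A \emph{cell} is a set which meets $\Omega$ and is the preimage under $\Pi$ of an open coordinate cube of side $\delta^2$. Define
\[
\sigma:=\sup\Big\{\int|v|^{p+1}\rho;\ v\in\cS\text{ is supported in a cell}\Big\}.
\]
This is finite by \eqref{eq:Sob}. With $z\cdot z:=\sum z_i^2$, consider the test function
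\[
\phi\,\operatorname{Re}\big((z\cdot z/|z\cdot z|)^{K/2}\big)\in H,
\]
where $\phi\not\equiv0$ is a smooth function of $\Pi$ and $|z\cdot z|$, independent of $K$, supported in a cell and away from $\{z\cdot z=0\}$. Its norm is at most $C(\delta)K$, and its weighted $L^{p+1}$-norm does not depend on $K$. Hence
\begin{equation}\label{eq:sigma}
\sigma\ge K^{-p-2}.
\end{equation}

Let $0\le\chi\le1$ be a smooth function of $\Pi$, supported in $\Omega$, with $\chi=1$ on $\{|\Pi|\le8\delta\}$ and $|\nabla\chi|\le C/\delta$. Set
\[
\eta:=e^{-\sqrt K},\qquad f(t):=\min(|t|,\eta)^{p-1}t,\qquad g(y,t):=\chi|t|^{p-1}t+(1-\chi)f(t),
\]
and
\[
I(w):=(p+1)\int_{\R^n}\int_0^{w(y)}g(y,t)\,dt\,\rho\,dy=I_0(w)+I_1(w),\qquad I_0(w):=\int\chi|w|^{p+1}\rho.
\]
On $\cS$ we have $0\le I_1\le C\eta^{p-1}$. By \eqref{eq:sigma} we may assume that
\begin{equation}\label{eq:eta}
\eta^{p-1}\le\delta^4\sigma.
\end{equation}
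The gradient $\nabla I$ is Lipschitz on bounded subsets of $H$. It is a compact map, since $H$ embeds compactly into $L^{p+1}(\Omega)$ and into $L^2(\rho\,dy)$.

Fix a smooth compactly supported map $\tilde\Pi$, independent of $\delta$, which equals $\Pi$ near $\Pi^{-1}(0)$. The barycenter
\[
b(w):=\int\tilde\Pi\,de_w\in\R^j
\]
is a Lipschitz function on $\cS$.

\begin{lemma}[Test family]\label{lem:test}
There are $C_1$ and a continuous map $\Gamma:\{a\in\R^j;\ |a|\le5\delta\}\to\cS$ such that $b(\Gamma(a))=a+O(\delta^2)$ and $I(\Gamma(a))\ge(1-C_1\delta^2)\sigma$.
\end{lemma}

\begin{proof}
Take $v\in\cS$ supported in a cell, with $\int|v|^{p+1}\rho\ge(1-\delta^2)\sigma$. Apply the dilation of $(z,\xi)$ and the translation in $\xi$ which move the center of the cube to $a$. Let $\Gamma(a)$ be the resulting function, normalized in $H$. It is supported where $\chi=1$ and $\Pi=a+O(\delta^2)$.

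On this support the density in \eqref{eq:measure} is constant up to a factor $1+O(\delta^2)$. By \eqref{eq:Hardy}, the term $\beta w^2$ contributes only $O(K^{-2})$ to the norm. By scaling, $I(\Gamma(a))$ is therefore a fixed multiple of
\[
\big(r^{\bar n-m}e^{-r^2/4}h(a_2)\big)^{1-q}\,(1+O(\delta^2)),\qquad r=r_0+a_1.
\]
The same formula holds for $v$ at the original center, which is $O(\delta)$. The first factor has a critical point at $a=0$, so it varies only by a factor $1+O(\delta^2)$.
\end{proof}

We will work in the set
\[
\cN:=\{w\in\cS;\ I(w)\ge(1-C_1\delta^2)\sigma\}.
\]

\begin{lemma}[Concentration in one cell]\label{lem:conc}
Every $w\in H$ satisfies
\begin{equation}\label{eq:best}
\int_\Omega|w|^{p+1}\rho\le(1+C\delta^2)\sigma\|w\|^{p+1}.
\end{equation}
If $w\in\cN$, then $I_0(w)=(1+O(\delta^2))\sigma$, and there is a cell $Q$ such that
\begin{equation}\label{eq:cell}
e_w(Q)\ge1-C\delta^2,\qquad\int_{\Omega\setminus Q}|w|^{p+1}\rho\le C(\delta^3+\delta^{p+1})\sigma.
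\end{equation}
In particular, $\Pi=b(w)+O(\delta^2)$ on $Q$.
\end{lemma}

\begin{proof}
Let $w\in\cS$. The \emph{core} of a cell is the preimage of the concentric cube of side $\delta^2(1-\delta^3)$. By averaging over translations, we find a grid of cells whose cores carry at least the fraction $1-2\delta^3$ of $\int_\Omega|w|^{p+1}\rho$.

For each cell $Q$ of the grid, take a function $0\le\phi_Q\le1$ of $\Pi$ which is supported in $Q$, equals $1$ on the core and satisfies $|\nabla\phi_Q|\le C\delta^{-5}$. By \eqref{eq:Hardy}, $\|\phi_Qw\|^2\le(1+\delta^2)e_w(Q)$ for large $K$. So the integral of $|w|^{p+1}\rho$ over the core is at most $(1+C\delta^2)\sigma e_w(Q)^q$. Summation gives
\[
\int_\Omega|w|^{p+1}\rho\le(1+C\delta^2)\sigma\max_Qe_w(Q)^{q-1}.
\]
This proves \eqref{eq:best}. If $w\in\cN$, then $I_0(w)\ge(1-C\delta^2)\sigma$ by \eqref{eq:eta}, so the maximizing cell has $e_w(Q)\ge1-C\delta^2$. The other cores contribute at most $C\sigma\delta^{2q}$ to the integral, and the complement of the cores contributes at most $C\delta^3\sigma$.
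\end{proof}

\subsection{Existence of a critical point}
For a unit vector $\nu\in\R^j$, consider the vector field
\[
X:=\frac{\nu_1}{r_0}(z\cdot\nabla_z+\xi\partial_\xi)+\nu_2\partial_\xi,
\]
where $z\cdot\nabla_z$ generates the real dilations of $\C^k$. We multiply it by a fixed smooth function of $\Pi$, independent of $\delta$, which equals $1$ near $0$ and has small support. Its flow $\Phi_\tau$ commutes with the symmetries. For $w\in\cS$ put
\[
w_\tau:=w\circ\Phi_{-\tau},\qquad T^\nu_\tau w:=w_\tau/\|w_\tau\|.
\]
This defines a flow on $\cS$ which is jointly continuous in $(\nu,\tau,w)$. A change of variables shows that $I(T^\nu_\tau w)$ and $b(T^\nu_\tau w)$ are $C^1$ in $\tau$.

\begin{lemma}\label{lem:flow}
If $w\in\cN$ and $b=b(w)$ satisfies $|b|\le6\delta$, then at $\tau=0$,
\begin{align*}
\frac d{d\tau}I(T^\nu_\tau w)&=\sigma\big((q-1)(\nu_1b_1+\gamma\nu_2b_2)+O(\delta^2+\delta^p)\big),\\
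\frac d{d\tau}b(T^\nu_\tau w)&=\nu+O(\delta).
\end{align*}
\end{lemma}

\begin{proof}
Let $Q$ be the cell in \eqref{eq:cell}. On $Q$ we have $\chi=1$ and $DX(\nabla w,\nabla w)=(\nu_1/r_0)|\nabla w|^2$. By \eqref{eq:measure} and the choice of $r_0$, we also have there
\[
\rho^{-1}\Div(\rho X)=\alpha+O(\delta^2),\qquad\alpha:=\frac{m\nu_1}{r_0}-\nu_1b_1-\gamma\nu_2b_2.
\]
Using \eqref{eq:cell}, \eqref{eq:Hardy} and $|\nabla\chi|\le C/\delta$, we find at $\tau=0$ that
\begin{align*}
\frac d{d\tau}\|w_\tau\|^2&=\int\r^{-1}\Div(\rho X)\,de_w-2\int DX(\nabla w,\nabla w)\rho=\alpha-\frac{2\nu_1}{r_0}+O(\delta^2),\\
\frac d{d\tau}I_0(w_\tau)&=\int\Div(\chi\rho X)|w|^{p+1}=\sigma\big(\alpha+O(\delta^2+\delta^p)\big).
\end{align*}
The derivative of $I_1(T^\nu_\tau w)$ is $O(\eta^{p-1}/\delta)=O(\delta^3\sigma)$. Now $I_0(T^\nu_\tau w)=I_0(w_\tau)/\|w_\tau\|^{2q}$, and $(q-1)m=2q$ gives
\[
\alpha-q\Big(\alpha-\frac{2\nu_1}{r_0}\Big)=(q-1)(\nu_1b_1+\gamma\nu_2b_2).
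\]
This proves the first formula. The same change of variables gives
\[
\frac d{d\tau}b(T^\nu_\tau w)=\int X\cdot\nabla\tilde\Pi\,de_w+O\Big(\int|\tilde\Pi-b|\,de_w\Big)=\nu+O(\delta).\qedhere
\]
\end{proof}

\begin{proposition}\label{pro:crit}
The restriction of $I$ to $\cS$ has a critical point $w\in\cN$ with $|b(w)|\le2\delta$.
\end{proposition}

\begin{proof}
The gradient on $\cS$ is $\nabla I(w)-\mu w$, where $\mu=\langle\nabla I(w),w\rangle$. On $\cN$ we have $\mu\ge(p+1)I_0(w)\ge\sigma$. Since $\nabla I$ is compact, any sequence in $\cN$ along which this gradient tends to zero has a convergent subsequence. Suppose that the proposition is false. Then the norm of the gradient has a positive lower bound on $\cN\cap\{|b|\le2\delta\}$. We define two continuous maps from $\cN$ to itself.

Choose a continuous function $0\le\theta_1\le1$, equal to $1$ on $[0,\delta]$ and to $0$ on $[2\delta,\infty)$. Let $\Psi_1(w)$ be obtained by following the upward gradient flow on $\cS$ for the time $\tau_1\theta_1(|b(w)|)$. Here $\tau_1>0$ is so small that $b$ moves by at most $\delta/4$.

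Choose a continuous function $0\le\theta_2\le1$, equal to $1$ on $[3\delta/4,3\delta]$ and to $0$ outside $(\delta/2,4\delta)$. Let $\Psi_2(w):=T^\nu_{\delta\theta_2(|b(w)|)}w$ with $\nu:=b(w)/|b(w)|$, and let $\Psi_2(w):=w$ if $b(w)=0$. Suppose that $\delta/2\le|b(w)|\le4\delta$. As long as $\tau\le\delta$ and the orbit stays in $\cN\cap\{|b|\le6\delta\}$, Lemma \ref{lem:flow} gives
\[
b(T^\nu_\tau w)=(|b(w)|+\tau)\nu+O(\delta\tau),\qquad\frac d{d\tau}I(T^\nu_\tau w)\ge c\delta\sigma.
\]
In the second inequality we used $p>1$ and the smallness of $\delta$. Hence the orbit cannot leave this set for $\tau\le\delta$. In particular, $\Psi_2$ decreases neither $I$ nor $|b|$.

The map $\Psi:=\Psi_2\circ\Psi_1$ thus has the following properties, for some $\kappa>0$.
\begin{enumerate}[(i)]
\item If $|b(w)|\ge4\delta$, then $\Psi(w)=w$.
\item If $|b(w)|\ge2\delta$, then $|b(\Psi(w))|\ge2\delta$.
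\item If $|b(w)|\le2\delta$, then $I(\Psi(w))\ge I(w)+\kappa$.
\end{enumerate}
In (iii), the gain comes from $\Psi_1$ if $|b(w)|\le\delta$, and from $\Psi_2$ otherwise.

Let $i\ge1$. By (i) and Lemma \ref{lem:test}, the map $a\mapsto b(\Psi^i(\Gamma(a)))$ equals $a+O(\delta^2)$ for $|a|=5\delta$. By Brouwer's theorem it vanishes at some $a$. By (ii), all the earlier iterates of $\Gamma(a)$ satisfy $|b|<2\delta$. By (iii), $I(\Psi^i(\Gamma(a)))\ge i\kappa$. This is impossible for large $i$, since $I$ is bounded on $\cS$.
\end{proof}

\subsection{Removing the truncation}\label{sub:decay}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Let $w$ be given by Proposition \ref{pro:crit}. By averaging test functions over the symmetries, with signs, we see that $w$ is a weak solution of
\begin{equation}\label{eq:trunc}
-\cL w=\Lambda g(y,w)\quad\text{in }\R^n,\qquad0<\Lambda\le\frac1{I_0(w)}\le\frac2\sigma\le2K^{p+2}.
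\end{equation}
By \eqref{eq:eta}, $\Lambda\eta^{p-1}\le2\delta^4$.

\smallskip
\noindent\textbf{Step 1: exponential decay in $L^2$}

For a small constant $a>0$, set
\[
\psi:=\exp\big(aK\min\{(|\Pi|-3\delta)_+,\delta\}\big)-1.
\]
This function vanishes on the cell $Q$ in \eqref{eq:cell}. Testing \eqref{eq:trunc} with $\psi^2w$ gives
\[
\|\psi w\|^2\le\int|\nabla\psi|^2w^2\rho+\Lambda\int_{\Omega\setminus Q}|w|^{p-1}(\psi w)^2\rho+C\delta^4\|\psi w\|^2.
\]
By H\"older's inequality, \eqref{eq:cell} and \eqref{eq:best}, the middle term is at most
\[
C\sigma^{-1}(\delta^2\sigma)^{1-1/q}\sigma^{1/q}\|\psi w\|^2=C\delta^{2-2/q}\|\psi w\|^2.
\]
We now fix $\delta$, small enough for all the preceding arguments and for the last two terms to be absorbed. The gradient $\nabla\psi$ is supported in $\Omega$ and satisfies $|\nabla\psi|\le aK(\psi+1)$. So \eqref{eq:Hardy} yields $\|\psi w\|^2\le Ca^2(\|\psi w\|^2+1)$. For small $a$ we obtain $\|\psi w\|\le1$, and hence
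\begin{equation}\label{eq:L2decay}
\int_{|\Pi|\ge4\delta}w^2\rho\le e^{-cK}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: pointwise bounds}

By \eqref{eq:Sob}, the potential $\Lambda g(y,w)/w$ has norm at most $K^C$ in $L^r(\{|\Pi|<10\delta\})$, where
\[
r=\frac{2d}{(d-2)(p-1)}>\frac d2.
\]
Truncated powers of $|w|$, multiplied by cut-offs depending on $\Pi$, are invariant. Moser's iteration can therefore be run with \eqref{eq:Sob}. Its constant is polynomial in the norm of the potential, because $r>d/2$. We get $|w|\le K^C$ in $\Omega$. Using \eqref{eq:L2decay}, we also get
\[
|w|\le\eps_K:=e^{-cK}\qquad\text{for }8\delta\le|\Pi|\le9\delta.
\]

Outside $\Omega$, the equation reads $\Div(\rho\nabla w)=\rho(\beta w-\Lambda f(w))$. The function $t\mapsto\beta t-\Lambda f(t)$ is odd and strictly increasing. Testing with $(\pm w-\eps_K)_+$ outside $\Omega$ gives $|w|\le\eps_K$ there. Next,
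\begin{equation}\label{eq:barrier}
\cL|y|^{-2\beta}=\Delta|y|^{-2\beta}=-2\beta(n-2-2\beta)|y|^{-2\beta-2}<0.
\end{equation}
Since $\Lambda\eps_K^{p-1}$ is small, $\bar w:=\eps_K(2n/|y|^2)^{\beta}$ is a supersolution in $\{|y|^2>2n\}$. This region does not meet $\Omega$. Testing there with $(\pm w-\bar w)_+$ gives $|w|\le\bar w$.

\smallskip
\noindent\textbf{Step 3: conclusion}

For large $K$ we have $\eps_K<\eta$, so $g(y,w)=|w|^{p-1}w$ everywhere. Therefore $W:=\Lambda^\beta w$ solves \eqref{eq:profile}, and it is $C^2$ by elliptic regularity. After adjusting $c$ and $C$, it satisfies both upper bounds in the theorem. Testing \eqref{eq:profile} with $W$ gives $\beta\int W^2\rho\le\int|W|^{p+1}\rho$, whence $\|W\|_{L^\infty}\ge\beta^\beta$. As a nonzero element of $H$, the function $W$ changes sign and is not radial.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:F} (i), Theorem \ref{thm:log} (i) and Corollary \ref{cor:rate}]
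Theorem \ref{thm:F} (i) is Proposition \ref{pro:main} with $M=A$.

Now let $u$ blow up at $T$, and rescale $(t/2,t]$ to $(-1,0]$. Suppose that the weak $L^{q_c}$-norm of $u$ is at most $M$ on this interval, with $M$ large. Then Proposition \ref{pro:main} and \eqref{eq:ODE} give
\[
\beta\log\frac{\beta t}{2(T-t)}\le e^{M^C}\Big(1+\int_{\R^n}|u(x,t)|^{q_c}dx\Big).
\]
Letting $t\to T$ proves Theorem \ref{thm:log} (i). For Corollary \ref{cor:rate}, take $M$ to be the maximum of a large constant and $\sup_{t'\le t}\|u(\cdot,t')\|_{L^{q_c}}$.
\end{proof}

In the rest of the paper, $W$ is given by Theorem \ref{thm:profile}, and $\epsilon:=e^{-cK}$ denotes the coefficient in its tail estimate. Fix a smooth cut-off $0\le\phi\le1$, equal to $1$ on $B(1)$ and supported in $B(2)$.

\begin{lemma}\label{lem:ext}
Let $u$ be a bounded solution on a time interval of length at most $1$, with continuous initial data supported in $B(2R)$, where $R\ge1$. Let $0<r(t)\le R$ be continuous. Suppose that
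\begin{equation}\label{eq:tail}
|u(x,t)|\le2\epsilon|x|^{-2\beta}
\end{equation}
on the parabolic boundary of $\{|x|>r(t)\}$. Then \eqref{eq:tail} holds throughout this region, and
\[
\int_{|x|>r(t)}|u(x,t)|^{q_c}dx\le C+C\epsilon^{q_c}\log\frac{3R}{r(t)}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:barrier}, $2\epsilon|x|^{-2\beta}$ is a stationary supersolution of \eqref{eq:main}. The comparison principle gives \eqref{eq:tail}. In particular, $|u|\le1$ and $|u_t-\Delta u|\le|u|$ for $|x|\ge2R$. If $t_0$ is the initial time, comparison with $e^{2(t-t_0)+2R-|x|}$ gives $|u|\le e^{2+2R-|x|}$ there. We use \eqref{eq:tail} for $|x|\le3R$ and the exponential bound for $|x|\ge3R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F} (ii)]
Put $T:=e^{-1/\epsilon}$ and
\[
U(x,t):=(T-t)^{-\beta}W(x/\sqrt{T-t}),\qquad-1\le t\le0.
\]
Let $r:=2\sqrt n$. Then $|U|\le\epsilon|x|^{-2\beta}$ for $|x|\ge r$, and
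\begin{equation}\label{eq:Ucore}
\int_{B(r)}|U(x,t)|^{q_c}dx\le K^C+C\epsilon^{q_c}\log(1/T)\le K^C.
\end{equation}
Let $u$ solve \eqref{eq:main} with $u(x,-1)=\phi(x/R)U(x,-1)$, where $R\ge r$ is chosen below. As long as $|u-U|\le1$, the difference satisfies a linear heat equation with potential bounded by $K^C/(T-t)$. Therefore
\[
\|(u-U)(\cdot,t)\|_{L^\infty}\le R^{-2\beta}(2/T)^{K^C}.
\]
Choose $\log R=K^{C'}/\epsilon$, with $C'$ so large that the right-hand side is less than $\epsilon r^{-2\beta}$. By continuity, $u$ exists up to $t=0$ and this estimate holds on $[-1,0]$.

Lemma \ref{lem:ext} now applies with $r(t)=r$. Together with \eqref{eq:Ucore} and $q_c>1$, it gives
\[
\sup_{-1\le t\le0}\int_{\R^n}|u(x,t)|^{q_c}dx\le K^C+C\epsilon^{q_c-1}K^{C'}\le K^{C_2}
\]
for a constant $C_2=C_2(n,p)$. On the other hand,
\[
\|u(\cdot,0)\|_{L^\infty}\ge\beta^\beta T^{-\beta}-1=\beta^\beta\exp(\beta e^{cK})-1.
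\]
It remains to take the largest even $K$ with $K^{C_2}\le A^{q_c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log} (ii)]
Let $X$ be the Banach space of continuous functions vanishing at infinity. Let $\cT$ be the time-one map of $w_s=\cL w+|w|^{p-1}w$ on $X$. It is defined and $C^1$ near its fixed point $W$.

By Duhamel's formula, $D\cT(W)$ is the sum of $e^{\cL}$ and an integral term. The operator $e^{\cL}$ has norm $e^{-\beta}$. The integral term maps bounded sets to sets which are bounded in $C^1$ and decay uniformly at infinity, because $|W|^{p-1}$ tends to zero. So this term is compact. We may therefore choose $\mu\in(e^{-\beta},1)$ such that the spectrum of $D\cT(W)$ avoids the circle of radius $\mu$. The spectral subspace $X_s$ for the inside of this circle has finite codimension. By density, it has a finite-dimensional complement $X_u\subset C_c^\infty(\R^n)$.

We use the local strong stable manifold theorem for $C^1$ maps of Banach spaces, which does not require invertibility; see \cite[Section 6]{Ru89}. It provides a continuous map $\Theta$ from a neighborhood of $0$ in $X_s$ to $X_u$, with $\Theta(0)=0$, such that
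\[
\|\cT^i(W+v+\Theta(v))-W\|_{L^\infty}\le C(W)\mu^i\|v\|_{L^\infty}\qquad\text{for all }i\ge0.
\]
Write $\phi(\cdot/R)W-W=v+v'$ with $v\in X_s$ and $v'\in X_u$. Both components tend to zero as $R\to\infty$. Then
\[
u_0:=W+v+\Theta(v)=\phi(\cdot/R)W+\big(\Theta(v)-v'\big)
\]
has compact support. The last bracket tends to zero and is supported in a fixed ball. For large $R$, we therefore have $|u_0|\le2\epsilon|x|^{-2\beta}$ for $|x|^2\ge2n$. By continuous dependence, the solution $w$ with $w(\cdot,0)=u_0$ converges uniformly to $W$ and satisfies
\[
\|w(\cdot,s)-W\|_{L^\infty}\le\epsilon(2n)^{-\beta}\qquad\text{for all }s\ge0.
\]

The function $u(x,t):=(1-t)^{-\beta}w(x/\sqrt{1-t},-\log(1-t))$ solves \eqref{eq:main} with initial data $u_0$ and blows up at $T=1$. We apply Lemma \ref{lem:ext} with $r(t)=\sqrt{2n(1-t)}$, and we use $|w|\le K^C$ for $|x|\le r(t)$. This gives $|u|\le K^C|x|^{-2\beta}$ everywhere, so the weak $L^{q_c}$-norm of $u$ stays below $K^{C_3}$ for a constant $C_3=C_3(n,p)$. It also gives
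\[
\int_{\R^n}|u(x,t)|^{q_c}dx\le K^C+C\epsilon^{q_c}\Big(\log R+\log\frac1{1-t}\Big).
\]
The upper limit in the theorem is thus at most $C\epsilon^{q_c}$. Taking the largest even $K$ with $K^{C_3}\le M$ completes the proof.
\end{proof}

\end{document}
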